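\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\title{Proof of the parity-conserving phase transition in one-dimensional nonequilibrium kinetic Ising models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The kinetic Ising chain with spin flips at zero temperature and spin exchanges at infinite temperature is proved to have both an Ising phase and an active phase. The boundary between them is located up to constant factors, uniformly in the rates, by a single dimensionless parameter. When this parameter is small the kink density decays as $t^{-1/2}$. The proof applies to a general class of parity-conserving branching annihilating random walks with small branching rate. It also gives noncoexistence and interface tightness for the one-dimensional rebellious, affine and Neuhauser--Pacala voter models near the voter point, a problem posed by Sturm and Swart.
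\end{abstract}

\section{Introduction}

A kinetic Ising chain in contact with two heat baths can have a phase transition although it is one-dimensional. In the model of Menyh\'ard [1] (NEKIM), spins flip at zero temperature and are exchanged at infinite temperature. The domain walls, or kinks, then perform a branching annihilating random walk (BAW) with two offspring. Simulations [1,2] show a line of transitions between an Ising phase and an active phase, in the universality class first seen by Grassberger et al.\ [3]. It was conjectured in [1] that activity requires a negative value of the Glauber parameter $\delta$. Mussawisade, Santos and Sch\"utz [4] found a self-duality of the model and used the fast-diffusion limit to identify the end points of the line. The field theory of Cardy and T\"auber [5] predicts that weak branching is irrelevant in one dimension, whereas Benitez and Wschebor [6] found the pure annihilation fixed point to be unstable.

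Rigorous results on the inactive side have relied on special rates. Sudbury [7] proved extinction for the two-offspring BAW, which is the line $\delta=0$ of NEKIM. On that line a single kink stays tight [8,9]. Bal\'azs and Nagy [10] extended tightness to dependent rates, under a hypothesis that excludes the hopping rates of $\delta<0$. Survival regimes, and hence changes of phase, were established for related models in [11,12]. For three standard voter models dual to parity-conserving BAW, Sturm and Swart [13] asked when noncoexistence occurs. Swart [14] showed that it follows from strong interface tightness, and recorded both properties as open for every nonzero branching rate. We know of no later solution.

Here we prove that the inactive phase persists under weak parity-conserving branching. For NEKIM we also prove activity under a condition that matches the condition for inactivity up to a constant factor. The main idea is to write a branched kink as the sum modulo 2 of three copies of the full process, each started from one kink. This gives a closed inequality for the duration and size of a branching excursion.

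\section{The model}

We work on the infinite chain in continuous time. A spin with no, one or two opposite neighbours flips at rate
\begin{equation}
w_{same}=0,\qquad w_{indif}=\frac{1-\delta}{2\Gamma},\qquad w_{oppo}=\frac{1+\delta}{\Gamma},
\end{equation}
respectively, where $\Gamma>0$ and $-1<\delta<1$. Neighbouring spins are exchanged at rate $p=p_{ex}$. Put
\begin{equation}
a=\frac{1+\delta}{2\Gamma},\qquad b=-\frac{\delta}{\Gamma},\qquad D=a+b,\qquad
\kappa=\frac{bp}{a^2}=\frac{-4\delta\,\Gamma p_{ex}}{(1+\delta)^2}.
\end{equation}
For $\delta\le0$ the flips can be described as follows. A spin copies each neighbour at rate $a$, and in addition flips at rate $b$ when its two neighbours differ.

The kinks then belong to the following class of particle systems on $\Z$. Fix integers $1\le r\le R$. At every site $x$ independent Poisson clocks trigger three kinds of events, and particles are always counted modulo 2.
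\begin{itemize}
\item[a)] \emph{Hop}, at rate $a>0$ for each $y$ with $1\le|y-x|\le r$: a particle at $x$ moves to $y$.
\item[b)] \emph{Swap}, at rate $b\ge0$: the contents of $x$ and $x+1$ are exchanged.
\item[c)] \emph{Branching}, at rate $p_B\ge0$ for each $B\subset[-R,R]$ of odd cardinality: a particle at $x$ is replaced by the set $x+B$.
\end{itemize}
We assume $p_B=p_{-B}$, and write $p=\sum_Bp_B$ and $D=a+b$. NEKIM has $r=R=1$ and the single type $B=\{-1,0,1\}$.

Let $\xi^A_t$ be the set of particles at time $t$ when the initial set is $A$, with the same clocks for all $A$. We call $\xi^x=\xi^{\{x\}}$ the \emph{cluster} of $x$. It always has odd cardinality. All the events are linear modulo 2, so
\begin{equation}\label{lin}
\xi^A_t=\bigoplus_{x\in A}\xi^x_t ,
\end{equation}
where $\oplus$ is symmetric difference. Two clusters that become equal remain equal. Write $\|A\|=\max_{y\in A}|y|$. The growth of $\|\xi^0_t\|$ is dominated by a multiple of a Poisson process, which provides all the integrability needed on bounded time intervals.

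Transposing the three maps defines a \emph{dual} spin system $X_t\in\{0,1\}^{\Z}$, which we identify with its set of ones. In a), $X(x)$ copies $X(y)$. In b), $X(x)$ and $X(x+1)$ are exchanged. In c), $X(x)$ becomes $\sum_{z\in x+B}X(z)$ modulo 2. Reversing the order of the clocks gives the usual cancellative duality [15]: for fixed $t$,
\begin{equation}\label{dual}
X_t\ \text{ has the law of }\ \{y:\ |X_0\cap\xi^y_t|\text{ is odd}\}.
\end{equation}
The dual of the NEKIM kinks with rates $(a,b,p)$ is the NEKIM spin system with rates $(a,p,b)$. This is the self-duality of [4], and it preserves $\kappa$.

Let $P(t)=\Pr(\xi^0_t\ne\xi^1_t)$ be the survival probability of two adjacent particles, and let $N(t)=\E|\xi^0_t|$. Let $P^*(t)$ and $N^*(t)$ be the same quantities for the domain walls of $X$. Thus $P^*$ is the survival probability of $X$ from $X_0=\{0\}$, and (\ref{dual}) gives
\begin{equation}\label{pstar}
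P^*(t)=\Pr\Big(0\in\bigcup_y\xi^y_t\Big).
\end{equation}
Both $P$ and $P^*$ are nonincreasing. For any initial state, a given site carries a particle with probability at most $P^*(t)$, and a given bond carries a wall of $X$ with probability at most $P(t)$. For a uniformly random initial state, every nonempty sum of initial values modulo 2 is a fair bit. In that case the densities of particles and of walls are
\begin{equation}\label{dens}
n(t)=\tfrac12P^*(t),\qquad n^*(t)=\tfrac12P(t).
\end{equation}

\section{Phase boundary, exponents}

We write $f\asymp g$ if $f/g$ stays between two positive constants in the limit considered.

\begin{theorem}
There are absolute constants $0<\kappa_1<\kappa_2<\infty$ such that NEKIM has the following properties.
\begin{itemize}
\item[(a)] If $\delta\le0$ and $\kappa\le\kappa_1$, then $n(t)\asymp P(t)\asymp t^{-1/2}$ as $t\to\infty$, and $\sup_tN(t)<\infty$. From every initial state the kink density is $O(t^{-1/2})$.
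\item[(b)] If $\kappa\ge\kappa_2$, then $n(t)$ and $P(t)$ have strictly positive limits.
\item[(c)] If $\delta\ge0$, then for every $p_{ex}$ each finite even set of kinks dies out almost surely.
\end{itemize}
\end{theorem}

Hence the boundary of the region where kinks survive lies in the band $\kappa_1\le\kappa\le\kappa_2$. Part (c) is the conjecture of [1], with activity understood as survival. The phase diagram of [1] uses the normalization $p_{ex}=1-2/\Gamma$, for which
\[
\kappa=\frac{-8\delta\,p_{ex}}{(1+\delta)^2(1-p_{ex})}.
\]
The theorem therefore determines the shape of the boundary at both ends:
\begin{equation}
-\delta_c\asymp1-p_{ex}\quad(p_{ex}\to1),\qquad\quad 1+\delta_c\asymp\sqrt{p_{ex}}\quad(p_{ex}\to0).
\end{equation}

Part (a) comes from a result for the whole class of section 2.

\begin{theorem}
For each $R$ there is $\varepsilon_R>0$ such that, whenever $pD\le\varepsilon_Ra^2$,
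\[
P(t)\asymp P^*(t)\asymp t^{-1/2},\qquad \sup_tN(t)<\infty,\qquad\sup_tN^*(t)<\infty .
\]
Moreover, modulo translations, the one-particle state of $\xi$ and the one-wall state of $X$ are positive recurrent.
\end{theorem}

\begin{proof}[Proof of Theorem 1(a)]
If $p\le b$, then $p^2\le\kappa a^2$, so $pD\le(\sqrt\kappa+\kappa)a^2$. Theorem 2 applies for small $\kappa$, and (\ref{dens}) gives the density. If $p>b$, apply Theorem 2 with $b$ and $p$ interchanged and read off the starred quantities.
\end{proof}

\begin{proof}[Proof of Theorem 1(c)]
For $\delta\ge0$, let a spin copy each neighbour at rate $D>0$, and adopt the majority of itself and its two neighbours at rate $2\delta/\Gamma$. This reproduces (1). Let $Y^A_t$ be the set of minus spins started from $A$, with the same clocks for all $A$. Copying, majority and exchange each map disjoint sets to disjoint sets.

If $A$ lies in an interval of $\ell$ sites, its translates by multiples of $\ell$ are disjoint. Hence $\sum_j\Pr(y\in Y_t^{A+j\ell})\le1$ for every $y$. Summing over $\ell$ consecutive values of $y$ gives $\E|Y^A_t|\le\ell$. By Fatou's lemma, $|Y^A_t|$ almost surely has a finite lower limit along integer times. From any state with at most $k$ minus spins, copying removes them all in unit time with probability bounded below in terms of $k$ and the rates. Extinction follows from L\'evy's zero--one law.
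\end{proof}

Theorem 2 is proved in section 4, and Theorem 1(b) in section 5.

\section{The Ising phase}

Choose the unit of time so that $D=1$. In this section $C$ denotes constants that depend only on $R$.

\subsection*{Three particles without branching}

Let $K=K_0/a$, where $K_0\ge1$ depends only on $R$. For $x\in\mathbb R^3$ put $u_{ij}=(|x_i-x_j|+K)^{-1}$ and
\begin{equation}
V(x)=(u_{12}u_{13}u_{23})^{-2/3},\qquad g(x)=V(x)\sum_{i<j}u_{ij}^2 ,
\end{equation}
except that $V=g=0$ when two coordinates coincide. At all other points $g\ge3$, by the inequality of arithmetic and geometric means. The function $V$ is a regularized power of the Vandermonde determinant, the familiar harmonic function of non-colliding walkers [16]. Let $L_0$ be the generator of three one-particle clusters moved by hops and swaps only.

\begin{lemma}
If $K_0$ is large enough, then $L_0V\le-g/9$ at every triple of distinct integers.
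\end{lemma}

\begin{proof}
Suppose first that $x_1<x_2<x_3$ and that both gaps exceed $r$. The particles then jump one at a time and keep their order. The jumps $z$ are symmetric, and the sum of their rates times $z^2$ is at least 2. Expand $V(x+ze_i)/V(x)$ in $z$ and sum over $i$. The coefficient of $z^2$ is
\[
-\tfrac29\sum_{i<j} u_{ij}^2+\tfrac49\,(u_{12}u_{13}-u_{12}u_{23}+u_{13}u_{23})
=-\tfrac29\sum_{i<j} u_{ij}^2+\tfrac49\,Ku_{12}u_{13}u_{23}.
\]
Since $u_{ij}\le1/K$, we have $Ku_{12}u_{13}u_{23}\le(u_{12}u_{13}u_{23})^{2/3}\le\frac13\sum u_{ij}^2$. So the coefficient is at most $-\frac2{27}\sum u_{ij}^2$. The remainder is at most $C\max u_{ij}^3$. Thus $L_0V\le(-\frac4{27}+C/K)\,g$.

Suppose next that some gap is at most $r$. Then a hop merges two clusters at rate at least $a$, and sends $V$ to zero. The other moves have total rate at most $C$ and multiply $V$ by at most $1+C/K$. So $L_0V\le(-a+C/K)V\le-aV/2$. Finally, $g\le3V/K^2\le3aV/K_0^2$ because $a\le1$.
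\end{proof}

\subsection*{The cost of an excursion}

We return to the full dynamics. For an odd set $B\subset[-R,R]$, let $\sigma_B$ be the first time at which $\xi^B$ is a single particle. Define
\begin{equation}\label{W}
W(T)=\max_B\ \E\Big[\int_0^{\sigma_B\wedge T}|\xi^B_t|\,dt+\sup_{t\le\sigma_B\wedge T}\|\xi^B_t\|^2\Big].
\end{equation}
This function is finite and nondecreasing, and $W(0)\le R^2$. It is continuous by dominated convergence.

Fix $T$ and write $W=W(T)$. We cut the history of a cluster up to time $T$ into \emph{steps}. A step begins whenever a clock acts on the cluster while it is a single particle. A hop or a swap is an instantaneous step. A branching starts an \emph{excursion}, a step that lasts until the cluster is again a single particle, or until $T$.

The \emph{displacement} of a step is the change in the midpoint $(\min+\max)/2$ of the cluster. The \emph{cost} of an excursion is the time integral of the number of particles, plus the square of the largest distance reached from its starting site. The cost bounds both the duration and the squared displacement. Given the past before it begins, an excursion has mean cost at most $W$. By reflection symmetry, every step has conditional mean displacement zero.

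Let $\zeta\le\zeta'\le T$ be stopping times for the filtration of all the clocks. For one cluster, let $S$ be the total cost of the excursions begun in $(\zeta,\zeta']$. Let $M_k$ be the partial sums of the displacements of the steps begun in $(\zeta,\zeta']$. Each step ends before the next begins, and the indicator of $(\zeta,\zeta']$ is predictable. Therefore $M_k$ is a martingale with mean zero. Excursions begin at rate at most $p$, and other steps at rate at most $C$. The compensation formula for Poisson processes and Doob's inequality give
\begin{equation}\label{wald}
\E S\le pW\,\E(\zeta'-\zeta),\qquad \E\max_kM_k^2\le C(1+pW)\,\E(\zeta'-\zeta).
\end{equation}
These statements also hold conditionally on the past up to $\zeta$. They concern one cluster at a time, and no independence between clusters will be used.

\begin{lemma}
There are $c_0\le1/6$ and $C_0\ge R^2$, depending only on $R$, such that
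\[
p\,(W(T)+K^2)\le c_0\quad\Longrightarrow\quad W(T)\le C_0K^2 .
\]
\end{lemma}

\begin{proof}
Run three clusters from distinct sites of $[-R,R]$. Call a time \emph{quiet} if all three are single particles. Let $\tau$ be the first quiet time at which two of them coincide, or $T$ if that is earlier.

\emph{Step 1: one interruption of the quiet state.} Suppose that the particles are at $x=(x_1,x_2,x_3)$ and that one of them branches at time $\zeta$. Let $\zeta'\ge\zeta$ be the next quiet time, or $T$ if that is earlier. Expectations in this step are conditional on the past before $\zeta$. The interval $[\zeta,\zeta')$ is covered by the first excursion and by the excursions begun in $(\zeta,\zeta']$. By (\ref{wald}), $\E(\zeta'-\zeta)\le W+3pW\,\E(\zeta'-\zeta)$. As $pW\le1/6$,
\begin{equation}\label{busy}
\E(\zeta'-\zeta)\le2W .
\end{equation}

Let $y_i$ be the midpoints at time $\zeta'$. Every step begun by $\zeta'$ has ended by then. So (\ref{wald}) and (\ref{busy}) give $\E y_i=x_i$ and $\E(y_i-x_i)^2\le CW$. Let $v\le CW$ be the variance of $y_i-y_j$. Using $\E|y_i-y_j|\le|x_i-x_j|+\sqrt v$, we get
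\[
\E(|y_i-y_j|+K)^2\le(|x_i-x_j|+K)^2+v+2K\sqrt v .
\]
The inequality of arithmetic and geometric means gives
\[
\frac{V(y)}{V(x)}\le\frac13\sum_{i<j}\frac{(|y_i-y_j|+K)^2}{(|x_i-x_j|+K)^2}.
\]
This holds however far the clusters have moved, and whether or not they have crossed. It follows that
\begin{equation}\label{jump}
\E V(y)-V(x)\le C(W+K^2)\,g(x).
\end{equation}

\emph{Step 2: two of three clusters merge quickly.} Evaluate $V$ at the three midpoints, and split its change up to $\tau$ into jumps in the quiet state and whole interruptions. Interruptions begin at rate $3p$ during quiet times. Lemma 1 and (\ref{jump}) yield
\[
0\le(2R+K)^2-\Big(\frac19-Cp(W+K^2)\Big)\,\E\int_0^\tau g\,\mathbf 1_{\rm quiet}\,dt .
\]
Choose $c_0$ so that the large bracket is at least $1/18$. Since $g\ge3$, the mean quiet time before $\tau$ is at most $CK^2$. By (\ref{busy}), the interruptions add at most $6pW$ times as much. Hence $\E\tau\le CK^2$.

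\emph{Step 3: closing the inequality.} If $|B|=1$, the expectation in (\ref{W}) is at most $R^2$. Otherwise let $\tau_B$ be the largest of the times $\tau$ over all triples in $B$. Then $\E\tau_B\le CK^2$.

If $\tau_B<T$, the clusters $\xi^x$ with $x\in B$ take at most two different values at time $\tau_B$. Since $|B|$ is odd, exactly one value occurs an odd number of times. By (\ref{lin}), $\xi^B$ coincides from then on with one cluster $\xi^x$. So $\sigma_B\wedge T$ comes no later than $\tau_B$ or, if that cluster is then in an excursion, the end of this excursion. Up to $\tau_B$ we always have $\xi^B\subset\bigcup_{x\in B}\xi^x$.

Let $S^x$ and $M^x_k$ refer to the cluster $\xi^x$ and the interval $(0,\tau_B]$. In all cases the random variable in (\ref{W}) is at most
\[
C\sum_{x\in B}\Big(1+\tau_B+S^x+\max_k(M^x_k)^2\Big).
\]
By (\ref{wald}), its mean is at most $C_0K^2$.
\end{proof}

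We have $pK^2=K_0^2pD/a^2$. So we can choose $\varepsilon_R$ to ensure that $p(2C_0+1)K^2\le c_0$. By Lemma 2, the continuous function $W(T)$ then takes no value in $(C_0K^2,2C_0K^2]$. It starts below this interval, so $W(T)\le C_0K^2$ and $pW(T)\le1/6$ for all $T$.

A cluster with more than one particle at time $t$ is in an excursion. Integrating over the starting time of this excursion gives
\begin{equation}\label{tight}
\E\big[\,|\xi^0_t|;\ |\xi^0_t|>1\big]\le\sum_Bp_B\int_0^t\E\big[\,|\xi^B_s|;\ \sigma_B>s\big]\,ds\le\frac16 .
\end{equation}
Thus $N(t)\le7/6$, and the one-particle state is positive recurrent. Applying (\ref{wald}) on $(0,t]$, with $\|\xi^0_t\|\le\max_k|M_k|+\sqrt S$, we also get
\begin{equation}\label{diff}
\E\|\xi^0_t\|^2\le Ct .
\end{equation}

\subsection*{Decay of the densities}

For $t\ge1$, (\ref{diff}) provides an integer $\ell\le C\sqrt t$ with $\Pr(\|\xi^0_t\|>\ell)\le1/4$. Then
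\[
\tfrac12\le\Pr(\xi^0_t\ne\xi_t^{2\ell+1})\le(2\ell+1)P(t),\qquad
\tfrac34\le\Pr(\|\xi^0_t\|\le\ell)\le(2\ell+1)P^*(t),
\]
where the last inequality uses (\ref{pstar}). These are the lower bounds in Theorem 2.

For the upper bounds we use a finite-time version of Swart's harmonic function [14]. For finite $X$ let
\[
\mu_s(X)=\E\big[\,|X_s|\ \big|\ X_0=X\big]=\sum_y\Pr(|X\cap\xi^y_s|\text{ is odd}).
\]
Add one site $z$ to $X$. The events $\xi^y_s=\{z\}$ increase this sum by $\Pr(|\xi^0_s|=1)\in[\frac56,1]$. The larger clusters containing $z$ change it by at most $\frac16$, by (\ref{tight}). So flipping one spin changes $\mu_s$ by an amount between $\frac12$ and $2$ in absolute value.

The process $Z_t=\mu_{T-t}(X_t)$ is a nonnegative martingale. Its jumps are at most 4, and $Z_T=|X_T|$. Let $k_t$ be the number of walls of $X_t$. Each wall causes single flips at rate $2a$ through nearest-neighbour copying. Hence, for stopping times $\zeta\le T$,
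\begin{equation}\label{qv}
\E(Z_\zeta-Z_0)^2\ge\frac a2\,\E\int_0^\zeta k_t\,dt .
\end{equation}
When $\zeta=T$, the left side is at most $\operatorname{Var}|X_T|$, also for random $X_0$.

First take $X_0=\{0\}$, so that $Z_0\le2$. Let $\zeta$ be the first time at which $Z\ge\sqrt T$, or $T$ if that is earlier. Then $\Pr(\zeta<T)\le2/\sqrt T$ and $\E Z_\zeta^2\le2(\sqrt T+4)$. As long as $X_t$ is nonempty, $k_t\ge2$. So (\ref{qv}) gives
\[
P^*(T)\le\frac2{\sqrt T}+\frac{2(\sqrt T+4)}{aT}.
\]

Next let $X_0$ be a uniformly random subset of $\{1,\dots,\ell\}$. Take $\zeta=T$, divide (\ref{qv}) by $\ell$, and let $\ell\to\infty$. At fixed $T$ the ends of the interval contribute $O(1)$ before the division, because $\|\xi^0_T\|$ has exponential tails. By (\ref{dens}), for the uniformly random initial state on $\Z$,
\[
\frac a4\int_0^TP(t)\,dt\le\sum_y\operatorname{Cov}\big(X_T(0),X_T(y)\big)=\frac14\sum_y\Pr(\xi^0_T=\xi^y_T).
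\]
The equality holds because distinct clusters give independent fair bits in (\ref{dual}). If $\xi^0_T=\xi^y_T$, one of the two clusters reaches distance $|y|/2$ from its origin. By (\ref{diff}), the last sum is therefore at most $C(1+\sqrt T)$. Since $P$ is nonincreasing, $P(T)\le C(1+\sqrt T)/(aT)$.

\subsection*{A single dual wall}

Now take $X_0=\{1,\dots,\ell\}$. Let $d(y)$ be the distance from $y$ to the nearest site with the opposite initial value. Each value of $d$ occurs at most four times. If $J$ sites have $X_T(y)\ne X_0(y)$, their values of $d$ therefore sum to at least $J^2/8$. By (\ref{dual}), site $y$ is among them with probability at most $\Pr(\|\xi^0_T\|\ge d(y))$. Hence
\[
\operatorname{Var}|X_T|\le\E J^2\le32\sum_{d\ge1}d\,\Pr(\|\xi^0_T\|\ge d)\le CT .
\]
Letting $\ell\to\infty$ in (\ref{qv}), we find
\begin{equation}\label{avg}
\int_0^TN^*(t)\,dt\le CT/a .
\end{equation}

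It remains to exclude a bounded number of walls drifting apart. The idea, that separated walls would each split again, is taken from [9,13]. Start from one wall and put $\pi_s=\Pr(k_s=1)$. Write $\operatorname{Av}f=\limsup_{T\to\infty}T^{-1}\int_0^Tf(t)\,dt$, and suppose that $\operatorname{Av}\pi=0$. By (\ref{avg}) there is a least $k$ for which $\chi_t=\mathbf 1\{k_t=k\}$ satisfies $\operatorname{Av}\E\chi_t>0$. Necessarily $k\ge3$.

If two of $k$ walls are within a fixed distance, then with probability bounded below there are $k-2$ walls one time unit later. By the minimality of $k$, such states have time average zero. If instead all $k$ walls are far apart, then with probability close to one they generate disjoint odd sets of walls in a further fixed time $s$. The total is then $k$ only if the first of these sets is a single wall. It follows that $\operatorname{Av}\E\chi_t\chi_{t+s}\le\pi_s$ for every $s$. By the Cauchy--Schwarz inequality,
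\[
(\operatorname{Av}\E\chi_t)^2\le\operatorname{Av}\E\Big(\frac1U\int_0^U\chi_{t+s}\,ds\Big)^2\le\frac2U\int_0^U\pi_s\,ds .
\]
The right side tends to zero as $U\to\infty$, which is a contradiction.

So $\operatorname{Av}\pi>0$, and the one-wall state is positive recurrent. The Markov property gives $\pi_sN^*(t)\le N^*(t+s)$. Averaging over $s$ and using (\ref{avg}) bounds $N^*(t)$ uniformly in $t$. This completes the proof of Theorem 2.

\section{The active phase}

We now consider the NEKIM kinks, with occupation numbers $\eta_i$ and generator $L$. Here $C$ denotes absolute constants. By self-duality and (\ref{dens}), it suffices to treat $p\le b$ and to bound both $P$ and $P^*$ away from zero.

We compare with oriented percolation, following Bramson and Durrett [17]. The block estimate has to be uniform in the rates, and we put it in the form of a supermartingale inequality.

\begin{lemma}
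For every $\varepsilon>0$ there is $\kappa_2$ with the following property. If $p\le b$ and $\kappa\ge\kappa_2$, there are an integer $m\ge2$, a time $T>0$, a set $\mathcal O$ of configurations, and functions $\Phi_t(\eta)\in[0,1]$, Lipschitz in $t\in[0,T]$, such that:
\begin{itemize}
\item[(i)] $\mathcal O$ is reflection symmetric and is determined by the sites in $[-m,m]$. It contains the full configuration and not the empty one.
\item[(ii)] $\Phi_t$ depends only on the sites in $[-3m,3m]$. We have $\Phi_0\le\varepsilon$ on $\mathcal O$, and $\Phi_T=1$ outside the translate $\mathcal O+m$.
\item[(iii)] $(\partial_t+L)\Phi_t\le\varepsilon/T$ for almost every $t$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem 1(b)]
For $j+n$ even and $n\ge0$, call $(j,n)$ occupied if the configuration at time $nT$ lies in $\mathcal O+jm$. Call a bond $(j,n)\to(j\pm1,n+1)$ bad if its first end is occupied and its second is not. All other bonds, including those below level 0, are good.

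The function $\Phi_t+\varepsilon(1-t/T)$ yields a nonnegative supermartingale. Attach a translated, and if necessary reflected, copy of it to each bond. If the first end is occupied, this copy starts at a value at most $2\varepsilon$. If the bond is bad, it ends at 1.

Consider bonds of one level with the same direction and the same $j$ modulo 8. No transition affects two of their supermartingales, so the product of these is again a supermartingale. Thus $k$ such bonds are all bad with conditional probability at most $(2\varepsilon)^k$, given the past. Each level has eight such classes. Conditioning level by level, any $k$ given bonds are all bad with probability at most $(2\varepsilon)^{k/8}$.

We apply the contour argument [18]. If only finitely many points can be reached from a given point along good bonds, they are surrounded by a dual circuit. Half of its edges cross bonds that lead forward out of the set, and these bonds are bad. This event has probability at most $\sum_{\ell\ge4}\ell\,3^\ell(2\varepsilon)^{\ell/16}$, which is below $\frac12$ for a suitable absolute $\varepsilon$. The same bound holds for paths traced backwards.

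Start from $\{-m,\dots,m+1\}$, which belongs to $\mathcal O$ and is a sum of $m+1$ adjacent pairs. The forward bound and (\ref{lin}) give $(m+1)P(t)\ge\frac12$ for all $t$. Next start from the full configuration. By the backward bound, there is a kink in $[-m,m]$ at time $2nT$ with probability at least $\frac12$. So $(2m+1)P^*(2nT)\ge\frac12$ for all $n$.
\end{proof}

\begin{proof}[Proof of Lemma 3]
We distinguish two cases, separated by a constant $\rho=\rho(\varepsilon)\le1$ chosen in the first. In both cases $\Phi$ is the minimum of 1 and an exponential. Property (iii) is automatic where $\Phi=1$.

\medskip\noindent
\emph{Case 1: $p\le\rho b$.} Put $m=\lceil50\sqrt{D/p}\,\rceil$ and $T=m^2/D$, so that $pT\ge2500$. We use a softened form of the empty-interval observable [19]. Let $0<\nu\le\frac12$ and $\theta=1-\nu$. For half-integers $x\le y$ and $z$, define
\[
Q(x,y)=\sum_{x<i<y}\eta_i,\qquad F=\theta^Q,\qquad G=1-F,\qquad I_z=\eta_{z-1/2}\,\eta_{z+1/2}.
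\]

\emph{The weight.} For real $u,v$ let $(\ell_1,\ell_2,\ell_3)=(1+u,\,v-u,\,1-v)$. Put $\psi(u,v)=(\ell_1\ell_2\ell_3)^{10}$ if all $\ell_i>0$, and $\psi=0$ otherwise. The \emph{core} is the region where all $\ell_i\ge\frac1{16}$. Let $\mathcal A=\partial_u^2+\partial_v^2-\partial_u-\partial_v$, $q_i=1/\ell_i$ and $q=\max q_i$. Since $\min q_i\le\frac32\le q$,
\begin{align*}
\mathcal A\psi/\psi&=100\big[(q_1-q_2)^2+(q_2-q_3)^2\big]-10(q_1^2+2q_2^2+q_3^2)-10(q_1-q_3)\\
&\ge50(q-\tfrac32)^2-40q^2-10q .
\end{align*}
The last expression exceeds 1 for $q\ge16$, and always exceeds $-600$. Thus
\begin{equation}\label{bump}
\mathcal A\psi\ge\psi-601\,\psi\,\mathbf 1_{\rm core}.
\end{equation}

From now on $\psi$ is evaluated at $(x/m-t/T,\ y/m-t/T)$. Write
\[
\langle f\rangle=m^{-2}\sum_{x<y}\psi f,\qquad H_t=\langle G\rangle,\qquad J=\langle F\,(I_x+I_y)\rangle .
\]
The intervals with $\ell_1,\ell_3\in[\frac1{32},\frac1{16}]$ contain every core interval. For large $m$ their total weight is at least $6h$, where $h>0$ is an absolute constant. As $G$ increases with the interval,
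\begin{equation}\label{core}
H_t\le3h\quad\Longrightarrow\quad G\le\tfrac12\ \text{ and }\ \nu QF\ge\tfrac12G\ \text{ on the core}.
\end{equation}
Here we used $G\le\nu Q$. We take $\mathcal O=\{H_0\ge2h\}$, which satisfies (i) once $m$ is large in terms of $\nu$.

We also need the bound
\begin{equation}\label{pairs}
\Big\langle F\sum_{x\le z\le y}I_z\Big\rangle\le CmJ .
\end{equation}
To prove it, replace $(x,y)$ by the longer of $(x,z)$ and $(z,y)$. This does not decrease $F$, and it decreases $\psi$ by a factor of at most $2^{10}$. The discarded end point takes at most $2m+1$ values.

\emph{Diffusion.} Split $L$ into stirring, which exchanges neighbouring occupation numbers at rate $D$, and reactions. The reactions are annihilation of adjacent pairs at rate $2a$ and branching at rate $p$. Checking the four possible occupations shows that an exchange across $y$ changes $G(x,y)$ by
\[
G(x,y+1)+G(x,y-1)-2G(x,y)+\nu^2F(x,y-1)\,I_y .
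\]
The mirror formula holds at $x$. We sum by parts, and use $F(x,y-1)\ge F(x,y)$ and the boundedness of the third derivatives of $\psi$. This gives
\begin{equation}\label{stir}
T(\partial_t+L_{\rm stir})H\ge m^{-2}\sum_{x<y}(\mathcal A\psi)G-\frac Cm+TD\nu^2J .
\end{equation}

One exchange changes $H$ by at most $C\nu/m$. For fixed $x$, the $j$th kink to the right of $x$ is adjacent to two values of $y$. So the absolute changes of $G(x,y)$ under exchange across $y$, summed over $y$, are at most $\sum_{j\ge1}2\nu\theta^{j-2}\le4$. The same holds at the left ends. The absolute changes of $H$ under all possible exchanges therefore sum to at most $C/m$, and
\begin{equation}\label{noise}
T\sum_{\rm stir}\text{rate}\cdot(\Delta H)^2\le C\nu .
\end{equation}

\emph{Reactions.} For a reaction write $\Delta H=\Delta^+-\Delta^-$, separating the intervals on which $G$ rises from those on which it falls. Both parts are at most $C\nu$.

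A kink can be removed only if it has a neighbouring kink. So $Q(x,y)$ falls at rate at most $2(a+p)\sum_{x\le z\le y}I_z$. When it does, $G$ falls by at most $(\theta^{-2}-1)F\le6\nu F$. On the other hand, an interval contains at least $Q-2\sum_{x\le z\le y}I_z$ kinks without neighbours. In a core interval, the branching of such a kink raises $G$ by at least $\nu F$. With (\ref{pairs}) we obtain
\begin{equation}\label{react}
\begin{split}
\sum\text{rate}\cdot\Delta^-&\le C(a+p)\nu mJ,\\
\sum\text{rate}\cdot\Delta^+&\ge p\langle\nu QF\,\mathbf 1_{\rm core}\rangle-Cp\nu mJ .
\end{split}
\end{equation}

\emph{The supermartingale.} Let $\lambda\ge1$, with $\lambda\nu$ small. For stirring we use $e^{-s}-1\le-s+s^2$, valid for $|s|\le1$. For reactions we use $e^{s'-s}-1\le2s'-s/2$, valid for $s,s'\in[0,1]$. In (\ref{stir})--(\ref{react}), the terms containing $J$ then have a favourable total sign provided that
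\begin{equation}\label{cond}
C(a+p)m\le D\nu .
\end{equation}
Under this condition, and by (\ref{bump}),
\[
Te^{\lambda H}(\partial_t+L)e^{-\lambda H}\le-\lambda\Big(H+\Big\langle\Big(\frac{pT}2\,\nu QF-601\,G\Big)\mathbf 1_{\rm core}\Big\rangle-\frac Cm-C\lambda\nu\Big).
\]
The right side is always at most $C\lambda$. If $H\le3h$, the core term is nonnegative by (\ref{core}). Define
\[
\Phi_t=\min\Big\{1,\ \exp\Big[\lambda\Big(\frac{3h}2+\frac{ht}{2T}-H_t\Big)\Big]\Big\}.
\]
Then $\Phi_0\le e^{-\lambda h/2}$ on $\mathcal O$, and $\Phi_T=1$ outside $\mathcal O+m$. Where $\Phi<1$ we have $H>3h/2$, and
\[
T(\partial_t+L)\Phi\le
\begin{cases}
\lambda\Phi\,(-h+C/m+C\lambda\nu)&\text{if }H\le3h,\\
C\lambda e^{-\lambda h}&\text{if }H>3h.
\end{cases}
\]
Choose first $\lambda$ large in terms of $\varepsilon$, and then $\nu$ small. Properties (i)--(iii) hold if $m$ is large enough and (\ref{cond}) is satisfied. But
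\[
m\ge\frac{50}{\sqrt\rho},\qquad\frac{(a+p)m}D\le\frac{51(a+p)}{\sqrt{pD}}\le51\big(\kappa^{-1/2}+\rho^{1/2}\big).
\]
So both requirements are met when $\rho$ is small and $\kappa$ is large in terms of $\varepsilon$.

\medskip\noindent
\emph{Case 2: $\rho b\le p\le b$.} Here $a\le b/\sqrt\kappa$. Let $\mathcal O$ be the set of configurations with a kink in $[-m/2,m/2]$. Let $d$ be the distance from the site $m$ to the nearest kink. Put $e^\gamma=1+\rho/2$, $T=9\gamma m/(b\rho^2)$ and
\[
\Phi_t=\min\Big\{1,\ \exp\Big[\gamma\Big(d-2m+\frac{3mt}{2T}\Big)\Big]\Big\}.
\]
Then $\Phi_0\le e^{-\gamma m/2}$ on $\mathcal O$, and $\Phi_T=1$ outside $\mathcal O+m$.

Fix one nearest kink. The distance $d$ can increase only if its site is vacated. Hops do this at rate at most $4a$, so they contribute at most $4a$ to $L\Phi$.

If $d\ge1$, an inward swap or a branching of this kink lowers $d$, at total rate $b+p$. If its outer neighbouring site is empty, the kink moves there by a swap at rate $b$. If that site is occupied, the kink is removed by a branching there at rate $p\le b$. In both cases $d$ rises by at most 1. So where $\Phi<1$,
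\[
(\partial_t+L)\Phi\le\Phi\Big[\frac{b\rho^2}6+b(e^\gamma-1)-(b+p)(1-e^{-\gamma})\Big]+4a\le4a .
\]
If $d=0$, swaps and branchings raise $d$ by at most 1, at rate at most $2b$. Then $(\partial_t+L)\Phi\le Cbe^{-\gamma m/2}+4a$. Altogether,
\[
T(\partial_t+L)\Phi\le C\rho^{-2}m\,\big(e^{-\gamma m/2}+\kappa^{-1/2}\big).
\]
Choosing first $m$ and then $\kappa_2$ large gives (i)--(iii).
\end{proof}

\section{Connection with nonlinear voter models}

The three one-dimensional models of Sturm and Swart have a competition parameter $\alpha\in[0,1]$, and reduce to linear voter models at $\alpha=1$. By equations (1.5)--(1.7) of [13], each is a system $X$ of section 2, with $b=0$ and the following rates.
\begin{itemize}
\item[a)] \emph{Rebellious voter model:} $r=1$, $R=2$, $a=\alpha$, and $p_B=1-\alpha$ for $B=\pm\{0,1,2\}$.
\item[b)] \emph{Neutral Neuhauser--Pacala model} [20] of range $R\ge2$: $r=R$, $a=\alpha/(2R)$, and $p_B=(1-\alpha)/(2R)^2$ for every three-point set $B\subset[-R,R]$ containing 0.
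\item[c)] \emph{Affine voter model} of range $R\ge2$: $r=R$, $a=\alpha/(2R)$, and $p_B=(1-\alpha)2^{1-2R}$ for every odd set $B\subset[-R,R]$.
\end{itemize}
In each case $pD/a^2\to0$ as $\alpha\to1$, so Theorem 2 applies.

\begin{corollary}
For each of these models there is $\alpha_0<1$ such that the following holds for $\alpha_0\le\alpha\le1$. Uniformly in the initial state, $\Pr(X_t(x)\ne X_t(x+1))=O(t^{-1/2})$, so every invariant law is concentrated on the two constant configurations. Every finite set of ones dies out. The interface between the two constant states is positive recurrent, and has a finite mean number of walls in equilibrium.
\end{corollary}

Extinction of finite sets follows from $P^*(t)\to0$ by linearity. The last assertion follows from $\sup_tN^*(t)<\infty$ by Fatou's lemma. This settles the open problem stated in the introduction of [14], and answers question Q4 of [13] in one dimension near $\alpha=1$. For small $\alpha$, coexistence is known in the rebellious model [13, Theorem 4] and in the Neuhauser--Pacala model [20, Theorem 1(b)]. Each of these two models therefore has a phase transition strictly inside $0<\alpha<1$.

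\section{Discussion}

Both phases seen in the simulations of NEKIM have been shown to occupy open regions of the parameter space. Up to constants, they are separated by the condition $bp\approx a^2$. This scale has a simple reading when $b\gg a\gg p$. A newly created pair needs a time of order $D/a^2$ to annihilate, and the active phase sets in when a further branching is likely within that time.

The Ising phase is stable because two of three nearby walkers meet in finite mean time. The three-walker problem is also the basis of the perturbative prediction in [5]. Lemma 2 shows that the finite mean persists when all later branchings are included. At small branching rate the density therefore keeps the exponent $1/2$ of pure annihilation.

Several questions remain. We have not evaluated $\kappa_1$ and $\kappa_2$, and we have not shown that there is only one transition between them. Nothing is proved here about the exponents at the transition. For $\delta>0$ we obtain extinction of finite even sets of kinks, but not the decay of the density from a random initial state. Finally, the results concern continuous time, whereas the simulations of [1,2] alternate flip and exchange updates.

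\section{References}
\begin{enumerate}
\item Menyh\'ard N, J. Phys. A \textbf{27} (1994) 6139; cond-mat/9407060
\item Menyh\'ard N and \'Odor G, Braz. J. Phys. \textbf{30} (2000) 113; cond-mat/0001101
\item Grassberger P, Krause F and von der Twer T, J. Phys. A \textbf{17} (1984) L105
\item Mussawisade K, Santos J E and Sch\"utz G M, J. Phys. A \textbf{31} (1998) 4381; cond-mat/9801104
\item Cardy J L and T\"auber U C, J. Stat. Phys. \textbf{90} (1998) 1; cond-mat/9704160
\item Benitez F and Wschebor N, arXiv:1207.6594
\item Sudbury A, Ann. Probab. \textbf{18} (1990) 581
\item Belitsky V, Ferrari P A, Menshikov M V and Popov S Y, Bernoulli \textbf{7} (2001) 119
\item Sturm A and Swart J M, Electron. Commun. Probab. \textbf{13} (2008) 165
\item Bal\'azs M and Nagy A L, arXiv:1501.00739
\item Blath J and Kurt N, Electron. Commun. Probab. \textbf{16} (2011) 271
\item Nagy A L, arXiv:1605.08625
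\item Sturm A and Swart J M, Ann. Appl. Probab. \textbf{18} (2008) 59; math/0701555
\item Swart J M, Electron. Commun. Probab. \textbf{18} (2013) no.\ 38; arXiv:1211.7178
\item Griffeath D, \emph{Additive and Cancellative Interacting Particle Systems}, Lecture Notes in Mathematics \textbf{724} (Berlin: Springer, 1979)
\item Fisher M E, J. Stat. Phys. \textbf{34} (1984) 667
\item Bramson M and Durrett R, Probab. Theory Relat. Fields \textbf{80} (1988) 293
\item Durrett R, Ann. Probab. \textbf{12} (1984) 999
\item ben-Avraham D, Burschka M A and Doering C R, J. Stat. Phys. \textbf{60} (1990) 695
\item Neuhauser C and Pacala S W, Ann. Appl. Probab. \textbf{9} (1999) 1226
\end{enumerate}
\end{document}
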